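\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\rhob}{\bar\rho}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
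\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Hom}{Hom}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newenvironment{proof}{\smallskip\noindent{\bf Proof.}\ }{$\Box$\smallskip\goodbreak}

\begin{document}

\title{On minimal lifts of odd irreducible mod $p$ Galois representations with values in a reductive group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Khare and Wintenberger constructed minimally ramified lifts of odd irreducible 2-dimensional mod $p$ representations of $G_\Q$. We extend their theorem to all reductive groups, all totally real fields $F$, and all prescribed local components of regular weight. The residual image is only assumed irreducible, and no auxiliary prime is allowed to ramify. For a connected group it suffices that $[F(\zeta_p):F]$ exceed the Coxeter number. For $\GL_2$ over $\Q$ this is their condition $p>3$.

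For any odd $p$ the lifts exist if one group of Galois invariants vanishes. They exist without that hypothesis if the local condition is dropped at a single place prime to $p$, which can be chosen at will.
\end{abstract}

\tableofcontents

\section{Introduction}

Fix an odd prime $p$, a totally real field $F$, a reductive group $\bG$, and an odd irreducible representation $\rhob:G_F\to\bG(k)$ over a finite field of characteristic $p$. For $F=\Q$, $\bG=\GL_2$ and $p>3$, Khare and Wintenberger \cite{KW} showed that $\rhob$ has a minimally ramified lift (if its Serre weight is at most $p+1$ and is not $p$). They obtained it from the finiteness of a deformation ring, which they deduced from the potential modularity of $\rhob$. Later versions of the argument have been limited to groups, residual images and local conditions covered by automorphy lifting theorems. We remove these limitations.

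We prove three things.
\begin{enumerate}
\item The representation $\rhob$ has a lift on any prescribed local components, of regular weight at $p$, provided $H^0(G_F,\fg^*(1))=0$ or one place is left free (Theorem \ref{lifts}). The vanishing is automatic if $\bG$ is connected and $[F(\zeta_p):F]$ exceeds its Coxeter number (Corollary \ref{coxeter}).
\item The corresponding global ring has the expected dimension, and is a flat complete intersection when the local rings are (Theorem \ref{rings}).
\item A semisimple Galois representation of a number field over $k((t))$ with bounded ramification has finite image (Theorem \ref{finite}). This is the input for 1 and 2.
\end{enumerate}

The closest earlier results are the following. Emerton, Gee, Pan and Zhu \cite{EGPZ}, building on \cite{KW2} and on work of Kisin, Gee and Snowden, treat all components for $\GL_2$ under the Taylor--Wiles hypothesis. They ask for that hypothesis to be replaced by the cohomological one, and for an extension to other groups. Polarized representations are treated in \cite{BLGGT} and \cite{BG}, for potentially diagonalizable components and adequate image. For general $\bG$ and large $p$, Fakhruddin, Khare and Patrikis \cite{FKP} construct geometric lifts by Ramakrishna's method, but these ramify at auxiliary primes.

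The passage from 3 to 1 is that of \cite{KW}, which goes back to de Jong \cite{dJ} and B\"ockle. The proof of 3 has the following ingredients.

- In characteristic $p$ one cannot see whether Hodge--Tate weights are regular, so a $\bG$-valued family can be studied on a unitary group. Comparisons of special fibres were used to prove finiteness in \cite{AC} and \cite{EGPZ}. We show that every local family of bounded depth lies, potentially, on one explicit crystalline component (Proposition \ref{local}).

- We approximate the family modulo a high power of $t$ by an automorphic representation. This uses the Dwork family of \cite{BLGHT} at a ramified prime of its coefficient field, and Harris's tensor product trick.

- We join the two by Hensel's lemma in a patched ring, with a constant depending only on the image. This idea is due to Thorne \cite{Th2}, for $\GL_2$ in characteristic 0. Patching up to bounded torsion is due to Skinner--Wiles, Pan and Newton--Thorne \cite{NT}, and the use of ultrafilters to Scholze. Our patched modules need not be finitely generated, and we prove a support theorem for them in the spirit of Calegari--Geraghty. We also use Taylor's Ihara avoidance \cite{Ta}.

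We do not treat $p=2$, which \cite{EGPZ} covers for $\GL_2$ and non-solvable image. Nor do we show that our lifts belong to compatible systems.

\section{Minimal $p$-adic lifts of odd irreducible $\bG$-valued representations}

We write $\eps$ for the cyclotomic character, of Hodge--Tate weight $-1$, and $\omega$ for its reduction. Let $\cO$ be the ring of integers of a finite extension of $\Q_p$, with uniformizer $\varpi$ and residue field $k$.

Let $\bG$ be a smooth affine group scheme over $\cO$, with $\bG^0$ split reductive and $\bG/\bG^0$ finite constant. Let $\bG'$ be the derived group of $\bG^0$, $\fg$ its Lie algebra over $k$, $d$ its dimension, and $b$ the number of positive roots. A continuous $\rhob:G_F\to\bG(k)$ is {\it odd} if $\dim\fg^{c}=b$ for every complex conjugation $c$. It is {\it irreducible} if it normalizes no proper parabolic subgroup of $\bG^0_{\bar k}$. We fix a lift $\mu:G_F\to(\bG/\bG')(\cO)$ of $\rhob$ modulo $\bG'$, and consider only lifts of $\rhob$ that induce $\mu$.

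A {\it local component} at $v\nmid p$ is the reduced closure $\Spec R_v$ of an irreducible component of the generic fibre of the lifting ring of $\rhob|_{G_{F_v}}$. For $v|p$ we use instead a potentially semistable lifting ring, of any inertial type and any regular Hodge type. By \cite[Theorem A]{BG}, $R_v$ has dimension $1+d$ in the first case and $1+d+b[F_v:\Q_p]$ in the second. The minimal conditions of \cite{KW} are local components.

Let $S$ and $T$ be disjoint finite sets of finite places. We assume that $S$ contains the places above $p$, and that $\rhob$ and $\mu$ are unramified outside $S\cup T$.

\begin{theorem}\label{lifts}
Let $p$ be odd, $F$ totally real, and $\rhob$ odd and irreducible. Choose a local component $R_v$ for each $v\in S$. Suppose that $H^0(G_F,\fg^*(1))=0$ or that $T\neq\emptyset$. Then $\rhob$ has a lift $\rho:G_F\to\bG(\overline{\Z}_p)$ which is unramified outside $S\cup T$ and lies on $R_v$ for every $v\in S$.
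\end{theorem}

\begin{cor}\label{coxeter}
Suppose $\bG$ is connected and $[F(\zeta_p):F]>h$, where $h$ is the largest Coxeter number of a simple factor. Then $H^0(G_F,\fg^*(1))=0$ for every irreducible $\rhob$, so Theorem \ref{lifts} applies with $T=\emptyset$. For $F=\Q$ the condition is $p>h+1$.
\end{cor}

\begin{proof}
We have $p>h$, so $\fg^*\simeq\fg$, and the nilpotent cone is cut out by homogeneous invariants of degree at most $h$. Suppose $G_F$ acts by $\omega^{-1}$ on $0\ne X\in\fg$. If $X$ is nilpotent, $\rhob$ normalizes its Kempf--Rousseau parabolic, which is proper. Otherwise an invariant of some degree $i\le h$ is nonzero at $X$, and then $\omega^i=1$.
\end{proof}

Let $R$ be the ring representing the lifts of $\rhob$ that are unramified outside $S\cup T$ and lie on the $R_v$. Theorem \ref{lifts} is a consequence of the next statement.

\begin{theorem}\label{rings}
Under the hypotheses of Theorem \ref{lifts}, every irreducible component of $\Spec R$ has dimension $1+d$ and generic point of characteristic $0$. If all the $R_v$ are Cohen--Macaulay (resp.\ complete intersections), then so is $R$, and $R$ is $\cO$-flat.
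\end{theorem}

If $H^0(G_F,\fg)=0$, then $R$ is a power series ring in $d$ variables over the unframed deformation ring, and the latter is therefore finite over $\cO$.

A representation of a $p$-adic field has {\it bounded depth} if some ramification group in the upper numbering acts trivially. A representation of a number field is {\it boundedly ramified} if it is unramified almost everywhere and has bounded depth above $p$. We use the theorem of Caruso and Liu \cite[Theorem 1.1]{CL}: for $p$ odd, the subquotients killed by $p$ of lattices in semistable representations with weights in a given interval have uniformly bounded depth.

\begin{theorem}\label{finite}
Let $p$ be odd and $K$ a number field. If $\rho:G_K\to\GL_m(k[[t]])$ is continuous and boundedly ramified, then its semisimplification over $\overline{k((t))}$ has finite image.
\end{theorem}

This is proved in Sections 3--5.

\smallskip\noindent{\bf Proof of Theorem \ref{rings}.}
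Put $R_\loc=\widehat\otimes_{v\in S}R_v$. It is equidimensional of dimension $1+d|S|+b[F:\Q]$. Let $h^i$ be the dimensions of the cohomology of the fibre of
$$R\Gamma(G_{F,S\cup T},\fg)\to\bigoplus_{v\in S}R\Gamma(G_{F_v},\fg).$$
Adding framings at $S$, the usual obstruction theory (see \cite[\S2.2]{CHT}, \cite[\S4]{BG}) presents a power series ring in $d|S|$ variables over $R$ as
$$R_\loc[[X_1,\dots,X_{h^1+d}]]/(f_1,\dots,f_{h^2}).$$
Oddness and the Euler characteristic formulas give $h^1-h^2=-b[F:\Q]-h^3$. By Poitou--Tate duality, $h^3$ is the dimension of the kernel of $H^0(G_F,\fg^*(1))\to\bigoplus_{v\in T}H^0(G_{F_v},\fg^*(1))$. It vanishes under either hypothesis. So all components of $R$ have dimension at least $1+d$. It remains to show that $\dim R/\varpi\le d$, for then $f_1,\dots,f_{h^2},\varpi$ is part of a system of parameters, and all the assertions follow.

All the lifts factor through one quotient of $G_F$ with finitely many, say $s$, topological generators. So $R/\varpi$ is a quotient of the completion of $\bG_k^s$ at $\rhob$. Fix an embedding $\bG\subset\GL_m$, and let $x$ be a $k'[[t]]$-point of $R$, with $k'$ finite. For $v|p$ the ring $R_v$ is reduced and $\cO$-flat. By Chevalley's lemma, finite quotients of its universal representation are subquotients of finite sums of specializations in characteristic $0$. Hence $x$ is boundedly ramified, and its characteristic polynomials are constant by Theorem \ref{finite}. The map $\bG_k^s/\!/\bG_k^0\to\GL_m^s/\!/\GL_m$ is finite \cite{Ma}. So $x$ lies in the fibre of $\bG_k^s\to\bG_k^s/\!/\bG_k^0$ through $\rhob$.

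By irreducibility and the Hilbert--Mumford criterion this fibre is a single $\bG^0$-orbit. The part of it with given image in $(\bG/\bG')^s$ is a finite union of $\bG'$-orbits, of dimension at most $d$. The points $x$ are Zariski dense in $\Spec R/\varpi$, so $\dim R/\varpi\le d$. $\Box$

\medskip\noindent{\bf Remarks:}

- One cannot drop both alternatives in Theorem \ref{lifts}, because of Serre's example with $p=3$ and $\rhob$ induced from $\Q(\sqrt{-3})$ (see the introduction of \cite{EGPZ}).

- Irreducibility was used only in the last paragraph. Both theorems also hold for a reducible $\rhob$, if every $k'[[t]]$-point of $R$ with constant characteristic polynomials lies in the orbit of $\rhob$.

\section{Local families of bounded depth}

Call a finite extension $K/\Q_p$ {\it large} if $\mu_p\subset K$ and $K_\infty=K(\mu_{p^\infty})$ is totally ramified over $K$. Every $K$ has a large finite extension. For large $K$ put $\Gamma=\mathrm{Gal}(K_\infty/K)$, let $E=\F_q((u))$ be the field of norms, $q=p^f$, and assume $\F_q\subset k$.

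Let $\cX_N$ be the Emerton--Gee stack of rank $N$ \'etale $(\varphi,\Gamma)$-modules. For a $k$-algebra $A$, let $\varphi$ denote the $A$-linear map $u\mapsto u^q$ of $A((u))$. A matrix $M\in\GL_N(A((u)))$ and a $u$-adically continuous cocycle $(G_\gamma)_{\gamma\in\Gamma}$ with $M\varphi(G_\gamma)=G_\gamma\gamma(M)$ define an $A$-point of $\cX_N$. We use the following from \cite[Chapters 3, 4, 6]{EG}.

- The stack $\cX_N$ has affine diagonal, lifting rings are versal to it, and $\cX_{N,\mathrm{red}}$ has dimension $[K:\Q_p]N(N-1)/2$.

- Crystalline representations of weights $0,\dots,N-1$ are the $\overline{\Z}_p$-points of a closed substack $\cX^{\rm cr}$. It is $p$-adic formal algebraic, flat and topologically of finite type over $\Z_p$. Its versal rings are the crystalline lifting rings, whose generic fibres are regular \cite{Ki}.

We need a variant of the family of \cite{BLZ}. Let $B_0$ be the $p$-adic completion of $\Z_p[a,(1-a^2)^{-1}]$. Over $B_0[[\pi]]$, with $\varphi_0(\pi)=(1+\pi)^p-1$ and $\xi=\varphi_0(\pi)/\pi$, put
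$$P=\begin{pmatrix}a&\xi\\-1&0\end{pmatrix}.$$
For $\gamma\in\Z_p^\times$ there is a unique $G_\gamma=1+\pi Z$ with $P\varphi_0(G_\gamma)=G_\gamma\gamma(P)$. Indeed $P\gamma(P)^{-1}\equiv1\bmod\pi$, and the equation reads $Z-\Psi(Z)=Z_0$, with $\Psi(Z)=P\varphi_0(Z)\,\xi\gamma(P)^{-1}$ integral. Modulo $p$, $\Psi$ is topologically nilpotent on multiples of $\pi$. Modulo $(p,\pi)$ it satisfies $\Psi^2=a^2\Psi$. So $1-\Psi$ is bijective.

By uniqueness $(G_\gamma)$ is a cocycle, and we get a family $V_a$ of $(\varphi,\Gamma)$-modules for $\Q_p$, of determinant $\eps^{-1}$. Where $a$ is a unit, the unit root line shows that $V_a$ is an extension of $\chi^{-1}\eps^{-1}$ by an unramified $\chi$ with $\bar\chi^2\ne1$. So it is crystalline there. These points are Zariski dense, so the whole family lies in the crystalline substack. At $a=0$ the matrices $G_\gamma$ and $P\varphi_0(P)$ are diagonal. Thus $V_0|_{G_{\Q_{p^2}}}=\psi_1\oplus\psi_2$, for conjugate crystalline characters of weights $(1,0)$ and $(0,1)$.

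\begin{prop}\label{local}
Let $x:G_K\to\GL_N(k[[t]])$ have bounded depth, $N\geq 2$. After finite extensions of $K$ and $k$, both $x$ and $\Sym^{N-1}V_0$ have trivial reduction, and they lie on a common irreducible component of the crystalline lifting ring of weights $0,\dots,N-1$.
\end{prop}

The conclusion persists under further extension of $K$. We first prove two lemmas.

\begin{lemma}\label{algebraize}
If $K$ is large, $x$ comes from a pair $(M_x,(G_\gamma))$ over $k[[t]]((u))$, and hence from a morphism $\Spec k[[t]]\to\cX_N$.
\end{lemma}

\begin{proof}
Let $V$ be the space of $x$. Put $\fM_i=(\cO_{E^{\rm sep}}\otimes_{\F_q}V/t^i)^{G_E}$ and $\fM=\varprojlim\fM_i$. The extensions $L_i/E$ cut out by the $V/t^i$ have depth at most some $\nu$, by \cite[\S3.3]{Wi}. So their differents divide a fixed $u^c$, and $u^c$ is a trace from each $\cO_{L_i}$. It follows that the injection $\fM/t^i\to\fM_i$ has cokernel killed by $u^c$. Therefore $\fM$ is free of rank $N$ over $k[[t,u]]$, and $\fM[1/u]/t^i$ is the $(\varphi,\Gamma)$-module of $V/t^i$.

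By class field theory $\det x$ is an unramified twist of a $k^\times$-valued character. So its module has a basis $e$ with $\varphi(e)/e$ a unit times a power of $u$. Write $\wedge^N\fM=k[[t,u]]\,u^jw\,e$ with $u\nmid w$. Stability under $\varphi$ gives $w\mid\varphi(w)$, and the quotient is $1$ modulo $u$. So $\fM[1/u]$ is \'etale.

Finally let $g\in G_K^y$, with $y$ so large that $g$ acts trivially on $V$. By \cite[3.3.4]{Wi} we have $(g-1)\cO_{L_i}\subset u^r\cO_{L_i}$ for all $i$, whenever $r\le\psi_{K_\infty/K}(y)-\nu$. Hence $(g-1)\fM\subset u^r\fM$, and $\Gamma$ acts $u$-adically continuously.
\end{proof}

\begin{lemma}\label{contract}
Let $M,M'\in\GL_N(A((u)))$. Suppose that $M$ and $M'^{-1}$ have poles of order at most $c$, that $r>2c$, and that $M\equiv M'\bmod u^{r+c}$. Then there is a unique $X\equiv1\bmod u^r$ with $M\varphi(X)=XM'$.
\end{lemma}

\begin{proof}
The map $X\mapsto M\varphi(X)M'^{-1}$ is a contraction of $1+u^rM_N(A[[u]])$.
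\end{proof}

\noindent{\bf Proof of Proposition \ref{local}.}
Enlarge $K$ so that it is large, $x$ is trivial modulo $t$, $4\mid f$, and $E$ contains $y$ with $y^{p+1}=\pi$. Choose the basis so that $M_x\equiv1\bmod t$.

{\it Step 1: a normal variety through both points.}
Modulo $p$, rescaling the basis by $y^{-1},y^{-p}$ turns $P$ into $\left(\begin{smallmatrix}ay^{1-p}&1\\-1&0\end{smallmatrix}\right)$. The matrix $M_2(a)$ of $\varphi=\varphi_0^f$ then has determinant $1$, and $M_2(0)=1$. Its upper left entry has leading term $a^fy^{1-q}$, and the other entries have smaller poles. Replacing the basis by its image under a power of $\varphi$ replaces $y$ by a power of itself. So we may take the valuation $H$ of $\vartheta=y^{q-1}$ as large as we wish. Put $M(a)=\Sym^{N-1}M_2(a)$. For $a\ne0$ we have
\begin{equation}\label{LDU}
M(a)=LDU,\qquad D=\mathrm{diag}(\vartheta^{2i-N-1}d_i),\qquad d_i\equiv a^{f(N+1-2i)}\bmod u,
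\end{equation}
with $L$ lower and $U$ upper unipotent, both $\equiv1\bmod u$.

Consider the Schubert variety of the coweight $H(N-1,N-3,\dots,1-N)$ in the affine Grassmannian. It is irreducible and normal \cite{Fa}, and on it the $i\times i$ minors lie in $\vartheta^{-i(N-i)}A[[u]]$. It contains $M(a)$, and it contains $M_x$ if $H$ is large. Let $c$ bound the poles of its matrices and their inverses, and fix $r>2c$.

An open neighbourhood of its base point is represented by matrices $M^-\in1+u^{-1}M_N(A[u^{-1}])$. Let $\cW$ be the product of this neighbourhood with the variety of polynomial matrices $M^+$ of degree $<r+2c$ with $M^+(0)$ invertible. It is normal, and carries the matrix $M=M^-M^+$.

Replace $K$ by a high layer of $K_\infty$. Lemma \ref{contract}, with $M'=\gamma(M)$, gives a unique cocycle $G_\gamma\equiv1\bmod u^r$ over $\cW$. We obtain $\cW\to\cX_N$. Factoring and truncating $M_x$ gives a $k[[t]]$-point of $\cW$ centred at $1$. In the same way $M(a)$ gives a map $Y\to\cW$ with $0\mapsto1$, where $Y$ is a neighbourhood of $0$ in $\Spec B_0\otimes k$. If the layer is high enough, Lemma \ref{contract} and its uniqueness assertion show that these induce the $(\varphi,\Gamma)$-modules of $x$ and of $\Sym^{N-1}V_a\bmod p$.

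It now suffices to prove the following for $\alpha=0$.

\smallskip
$(*_\alpha)$ {\it The completion of $\cW$ at the image of $\alpha\in Y$ maps into the component of the crystalline lifting ring that contains the completion at $\alpha$ of the family $\Sym^{N-1}V_a$.}
\smallskip

{\it Step 2: ordinary points.}
Suppose $\alpha\neq0$ and $\alpha^{2fj}\ne1$ for $0<j<N$. Let $A$ be an Artinian quotient of the local ring of $\cW$. The bounds on the minors show that $M=LDU$ over $A$, with $L,U$ integral and with units $d_i\in A[[u]]$, these data agreeing with (\ref{LDU}) modulo $(u,\fm_A)$.

For lower unipotent $X\equiv1\bmod(u,\fm_A)$, write $U\varphi(X)=L'D'U'$. The map $X\mapsto LDL'D^{-1}$ is a $u$-adic contraction. At its fixed point, $X^{-1}M\varphi(X)=DD'U'$ is upper triangular. As $\vartheta=\varphi(y)/y$, the diagonal characters of $G_E$ are unramified, and they are residually distinct. So the flag is $\Gamma$-stable. Since $X^{-1}G_\gamma\gamma(X)$ and $\gamma(y)/y$ are $1$ modulo $u$, the characters are unramified on $G_K$. Residually this is the flag of $\Sym^{N-1}V_\alpha$ defined by the unit root line.

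Consider the lifts of this flagged representation whose $i$-th character is an unramified twist of $\eps^{1-i}$. They form a formally smooth functor, because $H^2(G_K,\bar\chi)=0$ for $\bar\chi\ne1=\omega$. Its points in characteristic $0$ are ordinary, and are crystalline because the unramified parts are distinct. So it maps into one component, and it contains both completions. This proves $(*_\alpha)$. As $\cW$ is integral, it also shows that $\cW$ maps to $\cX^{\rm cr}$.

{\it Step 3: the condition is closed.}
Let $\Spf B\to\cX^{\rm cr}$ be a smooth chart over $\cO$ around the trivial representation. Let $\cW_B$ and $\mathcal Y_B$ be the pullbacks of $\cW$ and of the open part of $\Spf B_0\otimes\cO$ with special fibre $Y$. Keep only their connected components through a chosen point above $a=0$. Then $\cW_B$ is a normal variety, $\mathcal Y_B$ is $\cO$-smooth, and its special fibre $Y_B$ is irreducible and dominates $Y$.

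The normalization $\tilde B$ of $B$ is finite, and $\tilde B[1/p]=B[1/p]$. So $\mathcal Y_B$ maps to $\Spf\tilde B$, which gives a map $s$ from $Y_B$ to $\tilde\cW=\cW_B\otimes_B\tilde B$.

Let $\beta\in Y_B$ be a closed point above $\alpha$, made rational by enlarging $\cO$. By versality, the components of the lifting ring correspond to those of the completion of $B$. By excellence, the completion of $\tilde B$ at the image of $\beta$ is the normalization of the component named in $(*_\alpha)$. So $(*_\alpha)$ says that the completion of $\tilde\cW$ at $s(\beta)$ surjects onto that of $\cW_B$. The latter is integral and the map is finite, so this means $\dim_{s(\beta)}\tilde\cW=\dim\cW_B$. That is a closed condition on $\beta$. It holds on a dense set by Step 2, hence everywhere. $\Box$

\section{Automorphic approximations}

From now on we suppose that $\rho$ is a counterexample to Theorem \ref{finite}. Finite extensions of $k((t))$ have the same form, and we make them freely until the end of Lemma \ref{image}. Inertia at $v\nmid p$ has finite image, since it is quasi-unipotent and the characteristic is $p$.

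For a CM field $F$, a {\it polarized} representation is a homomorphism from $G_{F^+}$ to the group $\cG_n$ of \cite[\S2.1]{CHT}, with $G_F$ the preimage of $\cG_n^0=\GL_n\times\GL_1$, and with totally odd multiplier. See \cite[\S1.1]{BLGGT} for tensor products and for the passage from symplectic representations.

\subsection{A polarized representation with good image}

Semisimplify $\rho$ and induce it to $G_\Q$. The identity component of the Zariski closure of the image is reductive. It is not a torus, as boundedly ramified characters have finite order by class field theory. Let $H\ne1$ be its adjoint group.

Let $V$ be the simple $H$-module whose highest weight is the sum of the positive roots, and $v$ a highest weight vector. It extends to $\mathrm{Aut}(H)$, with pinned automorphisms fixing $v$. It is self-dual. The Tits lift $n_0$ of the longest Weyl element has square $1$ and commutes with pinned automorphisms. Evaluating the invariant form on $(v,n_0v)$ shows that it is symmetric and $\mathrm{Aut}(H)$-invariant. So $V$ is a boundedly ramified orthogonal representation of $G_\Q$. After a ramified quadratic extension it has a self-dual lattice. Put $N=2\dim V\ge6$ and $n=N^2$.

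We tensor $V$ with two induced representations. The characters needed exist by \cite[Lemma A.2.5]{BLGGT}. Below, $l_1,\dots,l_4\ne p$ are auxiliary primes, and at each of them all data other than the one specified are taken unramified.

- Let $L$ be imaginary quadratic, split at $p$ and ramified at $l_1$. Let $\psi:G_L\to k^\times$ satisfy $\psi\psi^c=\omega^{1-N}$ and have order $4$ on inertia above a split prime $l_2$. Put $\sigma=\mathrm{Ind}\,\psi$. Then $x_0=V\otimes\sigma$ is symplectic with multiplier $\omega^{1-N}$.

- Let $F_0$ be imaginary quadratic with $p$ inert. Let $L'$ be totally real of degree $N$ with group $S_N$, split at $p$, with inertia at $l_3$ a transposition. Let $\theta$ be a $p$-adic character of $G_{F_0L'}$ with $\theta\theta^c=\eps^{N-n}$, equal on inertia at the places above $p$ to $\psi_1^j\psi_2^{n-N-j}$, $0\le j<N$. Above a split prime $l_4$, let it ramify at just one conjugate pair of places, to prime order $l>4N$, $l\neq p$. Put $\Theta=\mathrm{Ind}_{F_0L'}^{F_0}\theta$.

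Then $x=x_0\otimes\bar\Theta$ is polarized for $F_0/\Q$, of rank $n$ over $k[[t]]$, with multiplier $\omega^{1-n}$.

Let $\Pi$ be the image of $G_{F_0(\mu_{p^\infty})}$ in $\GL(V)\times\GL_2\times\GL_N$. By bounded depth it is open in the image of $G_{F_0}$. So it is topologically finitely generated, and $\Pi_1=\Pi\cap(H\times1\times1)$ is Zariski dense in $H$. Let $\Pi_2,\Pi_3$ be the intersections of $\Pi$ with the other two factors. Inertia at $l_1,l_2$ shows that $\Pi_2$, which has order prime to $p$, contains the quaternion group. Inertia at $l_3,l_4$ shows that the monomial group $\Pi_3$ surjects onto $S_N$ and contains $\mu_l^N$.

A {\it marked element} is an element $g\in\Pi$ together with the projector $e$ onto a simple eigenvalue of $x(g)$.

\begin{lemma}\label{image}
Over $\overline{k((t))}$:

(i) the projectors of the marked elements span $M_n$;

(ii) a cocycle $c:\Pi\to M_n$ with $\tr(e\,c(g))=0$ for all marked $(g,e)$ is a coboundary.
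\end{lemma}

\begin{proof}
Let $a$ be the exponent of the image of $\sigma\otimes\bar\Theta$. Call an eigenvalue $\alpha$ of $g\in\GL(V)$ {\it strong} if $\alpha^a$ is a simple eigenvalue of $g^a$. Its product with a simple eigenvalue on $\sigma\otimes\bar\Theta$ is simple. Having a strong eigenvalue is an open condition. It is nonempty on each component of $\mathrm{Aut}(H)$: multiply a pinned automorphism by a generic value of the sum of the positive coroots.

(i) The $H$-conjugates of the highest weight projector span $\mathrm{End}\,V$, since pairs of opposite Borel subgroups are dense among all pairs. By density of $\Pi_1$, the projectors onto strong eigenvalues of its elements span $\mathrm{End}\,V$. The projectors of noncentral quaternions span $M_2$, and their eigenvalues have ratio $-1$.

It remains to span $M_N$ by projectors onto eigenvalues $\beta$ of elements $g\in\Pi_3$ with $\beta^2$ simple for $g^2$. Diagonal elements give the $E_{ii}$. For $i\ne j$, lift a cycle through $i,j$ of length $3$ or $5$, different from $p$, and adjust it by $\mu_l^N$ outside the cycle. This gives a projector with nonzero $(i,j)$ entry. Conjugation by $\mu_l^N$ isolates $E_{ij}$.

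(ii) Let $\tilde H$ be the Zariski closure of the group of pairs $(c(g),g)$. Choosing a simple eigenvalue is an \'etale, hence open, operation. So all points of $\tilde H$ satisfy the trace conditions. By (i), the projection to the second factor is injective on points of $\tilde H$, so $\tilde H^0$ is reductive. Simple modules of a connected reductive group have no self-extensions \cite[II.2.12]{Ja}. Subtracting a coboundary, we may assume that $c$ vanishes on $\Pi_1$, and then also on the normal subgroup $\Pi_2\times\mu_l^N$, of order prime to $p$.

Now $c$ takes values in the diagonal matrices of the last factor, a permutation module. By Shapiro's lemma it suffices to show that $c(g)_{11}=0$ when $g$ fixes the first index. Multiplying $g$ by elements of $\Pi_2$, $\mu_l^N$ and $\Pi_1$ in turn, we can mark it with a projector $e'\otimes E_{11}$. Then $c(g)_{11}=\tr((e'\otimes E_{11})c(g))=0$.
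\end{proof}

Fix a finite set $\Sigma$ of marked elements for which (i), and (ii) for continuous cocycles, already hold. Enlarge $k((t))$ so that their eigenvalues are rational. Write each projector as $t^{-a}ww^*$, with $w$ a primitive vector and $w^*$ a primitive covector. A {\it constant} will mean an integer depending only on these data.

Call a CM field $F\supset F_0$ {\it admissible} if $\zeta_p\notin F$ and $G_{F(\mu_{p^\infty})}$ surjects onto $\Pi$. By the Frattini argument, this is preserved by CM extensions linearly disjoint from a suitable finite extension. Put $M=\ad\,x(1)\otimes k((t))/k[[t]]$.

\begin{lemma}\label{detect}
There is a constant $C_0$ with the following property. Let $F$ be admissible, and $S$ a finite set containing the places above $p$ and those where $x$ ramifies. Then $t^{C_0}H^0(G_{F^+},M)=0$, and there are $\gamma_1,\dots,\gamma_q\in G_{F(\mu_{p^\infty})}$, lifting members of $\Sigma$, such that $t^{C_0}$ kills every $c\in H^1(G_{F^+,S},M)$ with $w_i^*c(\gamma_i)w_i=0$ for all $i$.
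\end{lemma}

\begin{proof}
The module $H^1(G_{F^+,S},M)$ is Artinian, so we may impose the condition for all lifts of all members of $\Sigma$. Comparing two lifts and using (i), we find that a constant power of $t$ kills the values of $c$ on the kernel of $G_{F(\mu_{p^\infty})}\to\Pi$. So a constant multiple of $c$ restricts to a class in the kernel of $H^1(\Pi,M)\to(k((t))/k[[t]])^\Sigma$. This kernel is finite by (ii).

A further constant multiple therefore comes from $H^1(\mathrm{Gal}(F(\mu_{p^\infty})/F^+),M^\Pi)$. The scalars have finite index in $M^\Pi$. On them the abelian group $\mathrm{Gal}(F(\mu_{p^\infty})/F^+)$ acts by $\omega\delta_{F/F^+}\ne1$, so they have no cohomology. Both assertions follow.
\end{proof}

\subsection{Approximation by the Dwork family}

If $A$ is a $W(k)[[t]]$-algebra with $p\in t^mA$, then $A/t^m$ is a $k[t]/t^m$-algebra. So it makes sense for an $A$-valued object to be congruent to $x$ modulo $t^m$.

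\begin{prop}\label{approx}
Let $m\ge1$. After enlarging $k$, there are an admissible $F$, a ring $\cO$, an element $t_0\in\varpi\cO$ with $p\in t_0^m\cO$, and $y:G_{F^+}\to\cG_n(\cO)$ with multiplier $\eps^{1-n}$, such that $y\equiv x\bmod t^m$ under $t\mapsto t_0$. The representation $y$ is attached to a regular algebraic conjugate self-dual cuspidal $\pi$. Moreover $F/F^+$ is unramified at finite places, and there is a finite set $S=S_p\sqcup\{v_0\}\sqcup S_2$ of split places, $S_p$ being those above $p$, such that:

(i) $x$ is unramified outside $S_p$, and trivial modulo $t^m$ at each $v\in S$;

(ii) $\pi$ is unramified outside $S_2$, and at $v\in S_2$ it has Iwahori fixed vectors and $\mathbf Nv\equiv1\bmod p^n$;

(iii) for $v\in S_p$, the field $F_v$ is large and $x|_{G_{F_v}}$ lies on the crystalline component of $y|_{G_{F_v}}$.
\end{prop}

We fix a place of $F$ above each split place, and denote it by the same letter.

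\begin{proof}
We use \cite[Theorem 2.1]{PT}: a pure, regular, totally odd polarized weakly compatible system becomes a sum of cuspidal automorphic ones over a CM extension, which can be taken linearly disjoint from any given finite extension. We increase $m$ so that representations congruent to $x$ or $x_0$ are absolutely irreducible over every admissible field. All extensions below are chosen admissible. Soluble ones with prescribed completions are provided by \cite[Lemma 4.1.2]{CHT}.

{\it Step 1: approximating $x_0$.}
For odd $d>N+1$, \cite[\S\S4--5]{BLGHT} constructs a family $\mathcal V$ of rank $N$ motives on $\mathbb P^1-(\mu_d\cup\{\infty\})$ over $\Q(\zeta_d)^+$, with coefficients in $\Q(\zeta_d)^+$. The fibres give pure compatible systems, symplectic with multiplier $\eps^{1-N}$, of weights $0,\dots,N-1$. Geometrically $\mathcal V$ is the pullback by the $d$-th power map of a hypergeometric local system. The monodromy of the latter is regular unipotent at $\infty$ and a transvection at $1$. At $0$ it is an element $B$ with eigenvalues $\eta^{\pm1},\eta^{\pm3},\dots,\eta^{\pm(N-1)}$, with $\eta$ of order $d$. For $\lambda\nmid2d$ the geometric monodromy modulo $\lambda$ is $\Sp_N(k_\lambda)$. The family is cut out by a finite group acting on the Dwork hypersurfaces, so with rational coefficients it has realizations at $\lambda\mid d$ as well.

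Take $d=p^rl_0$ and $\lambda\mid p$. Here $l_0$ is a large prime, unramified in all our data, with $k\subset k_\lambda$; it exists by Zsigmondy's theorem. Then $F_0\Q(\zeta_d)^+$ is admissible. Let $t_0$ be a uniformizer at $\lambda$. It has the same valuation as $\zeta_{p^r}-1$. Take $r$ so large that $t_0^m$ divides a uniformizer of the coefficient field of $\Theta$. Then $\Theta\equiv\bar\Theta\bmod t_0^m$.

In Levelt's basis the hypergeometric group has the same reduction as the one for $d=l_0$, namely $\Sp_N(k_\lambda)$. So the stable lattice is unique up to scaling, and we may take it self-dual. The matrix $B^{l_0}$ is $1$ modulo $\lambda$, but its eigenvalues show that it is not $1$ modulo $\lambda^2$. The Lie algebra $\mathfrak{sp}_N(k_\lambda)$ is perfect, and is a simple $\F_p[\Sp_N(k_\lambda)]$-module. Hence the group surjects onto $\Sp_N(\cO_\lambda/\lambda^m)$. This group is perfect, so the monodromy of the pullback $\mathcal V$ surjects onto it too.

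The curve of symplectic isomorphisms $\mathcal V/\lambda^m\simeq x_0\otimes\cO_\lambda/\lambda^m$ is thus geometrically connected. It has real points, since for odd $p$ the involutions of multiplier $-1$ are all conjugate.

Let $v|p$, and let $\lambda'$ have residue characteristic $l'\neq p$. After a finite extension and a Kummer cover, the $\lambda'$-adic monodromy on a small punctured $v$-adic disc around $\infty$ is pro-$l'$. By Abhyankar's lemma, the monodromy operator of the fibre with coordinate $s$ is then $\mathcal N_0+v(s)\mathcal N_\infty$, with $\mathcal N_\infty$ regular nilpotent. So it is regular nilpotent on a nonempty $v$-adic open set.

Moret-Bailly's theorem \cite[Proposition 3.1.1]{BLGGT} gives a totally real point of the curve in these open sets, with the required disjointness. By \cite{PT} we obtain, over an admissible field, a cuspidal automorphic $y_0\equiv x_0\bmod t^m$ of weight $0$. By local-global compatibility it is a twist of Steinberg above $p$, and so it is ordinary \cite[\S5]{Ge}.

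{\it Step 2: spreading the weights.}
After a soluble extension, $y_0$ comes from an ordinary form of Iwahori level at $p$ on a definite unitary group. The ordinary Hecke algebra is finite and torsion-free over the weight algebra, and its points of dominant algebraic weight are classical and ordinary \cite[\S2]{Ge}. So $y_0$ is a limit of ordinary automorphic points whose Hodge--Tate weights at the chosen places above $p$ are $0,\kappa,\dots,(N-1)\kappa$, where $\kappa=1+(p-1)p^i$ and $i\to\infty$. As $y_0$ is absolutely irreducible, suitable conjugates of these polarized representations converge to $y_0$. Choose one, $y_1$, with $\kappa\ge N$ and $y_1\equiv y_0\bmod t_0^m$. It is crystalline above $p$ because $\kappa>1$.

{\it Step 3: the tensor product.}
The representation $y=y_1\otimes\Theta$ is congruent to $x$ and belongs to a pure, regular, totally odd polarized compatible system. By \cite{PT} it becomes cuspidal automorphic.

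Over a sufficiently large local field above $p$, all reductions are trivial. There $y_1$ lies on the same component as the sum of its diagonal characters, and residually trivial unramified twists of summands do not change components \cite[\S1.4]{BLGGT}. So $y$ lies on the component of $\bigoplus_{i=1}^N\chi_i\otimes\Sym^{N-1}V_0$, for crystalline characters $\chi_i$ with trivial reduction. Apply the map $r\mapsto\bigoplus\chi_i\otimes r$ to the component of Proposition \ref{local} for $x_0$. Its image is irreducible, and contains both this point and $x=x_0^{\oplus N}$. A last soluble base change gives (i)--(iii), and $v_0$ exists by Chebotarev's theorem.
\end{proof}

\section{Patching, and the proof of Theorem \ref{finite}}

Let $F,S,y$ be as in Proposition \ref{approx}. The precision will be a constant, specified after Lemma \ref{hensel}.

\subsection{The Galois side}

Take the $\gamma_i$ of Lemma \ref{detect}, with projectors $t^{-a_i}w_iw_i^*$. For each $j$ choose a set $Q_j$ of distinct places $v_{1,j},\dots,v_{q,j}\notin S$, split in $F(\mu_{p^j})$, whose Frobenius elements tend to the $\gamma_i$ in $G_{F^+,S}$.

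Let $\Gamma_j$ be the Galois group over $F^+$ of the maximal pro-$p$ extension, unramified outside $S\cup Q_j$, of the field cut out by $\bar x$ and $\omega$. Define $\Gamma_0$ likewise with $Q_0=\emptyset$. These groups have a bounded number of generators.

So there is a finitely generated free group $\Phi$ with maps $\Phi\to\Gamma_j$ of dense image, as follows. Some of its generators map to fixed topological generators of the $G_{F_v}$, $v\in S$. Others, $\phi_i$ and $\tau_i$, map to a Frobenius and a generator of tame inertia at $v_{i,j}$. We pass freely to subsequences. Thus we assume that the maps $\Phi\to\Gamma_0$ converge, and that the preimage $\Phi^0$ of $G_F$ is independent of $j$. Through the limit, which has dense image, $x$ and $y$ are representations of $\Phi$.

Let $X$ be the affine $W(k)[t]$-scheme of the following data:

- a homomorphism $r:\Phi\to\cG_n$ with $r^{-1}(\cG_n^0)=\Phi^0$, and framings $g_v\in\GL_n$ for $v\in S$;

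- for each $i$, a vector $w_i$, a covector $w_i^*$ and scalars $\alpha_i,\delta_i$, with
\begin{equation}\label{TW}
w_i^*w_i=t^{a_i},\qquad r(\phi_i)w_i=\alpha_iw_i,\qquad w_i^*r(\phi_i)=\alpha_iw_i^*.
\end{equation}

Put $\zeta_i=1+t^{a_i}\delta_i$. A point is {\it good} if $t\ne0$, $r|_{\Phi^0}$ is absolutely irreducible, and each $\alpha_i$ is a simple eigenvalue. This is an open condition. With $g_v=1$ and $\delta_i=0$, $x$ is a good point. Let $\cR$ be the completed local ring of $X$ at its reduction.

Let $\cR_j$ be the quotient of $\cR$ on which $r$ comes from a continuous representation of $\Gamma_j$ with multiplier $\eps^{1-n}$, and $r(\tau_i)=1+\delta_iw_iw_i^*$. We may assume that the ideals of the $\cR_j$ stabilize modulo each power of the maximal ideal. Let $\cR_\infty$ be the limiting quotient. Then $x$ is a point of $\cR_\infty$.

Let $\cL$ be the power series ring over $W(k)$ on the entries of the matrices $g_v^{-1}r(\gamma)g_v-1$, where $\gamma$ runs over the local generators at the places $v\in S$. Write $\cR$ as a quotient of $\cL[[t,X_1,\dots,X_g]]$, and put
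$$e=n^2+2q-[F^+:\Q]n(n-1)/2.$$

\begin{lemma}\label{jacobian}
There are a constant $C$ and series $f_1,\dots,f_{g-e}\in\cL[[t,X]]$, vanishing in $\cR_\infty$, whose Jacobian $J=(\partial f/\partial X)(x)$ satisfies $JJ'=t^C$ for some matrix $J'$ over $k[[t]]$.
\end{lemma}

\begin{proof}
Let $\Omega$ be the pullback along $x$ of the continuous differentials of $\cR_\infty$ over $\cL[[t]]$. By the theory of elementary divisors, we must show that exactly $e$ cyclic summands of $\Omega$ are not killed by $t^C$.

Fix $a$ and take $j$ large. An element of $\Hom(\Omega,k[t]/t^a)$ is a cocycle of $G_{F^+,S\cup Q_j}$ in $\ad\,x/t^a$, with trivializations at $S$, and with a tangent vector $(dr(\phi_i),dw_i,dw_i^*,d\alpha_i,d\delta_i)$ inducing it at each $v_{i,j}$. Since $w_i,w_i^*$ are primitive, (\ref{TW}) defines a smooth scheme near $x$. Its tangent module is free of rank $(2n-1)+(n-1)^2+2=n^2+2$.

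The image of this module in $H^1(G_{F_{v_{i,j}}},\ad\,x/t^a)$ is a local condition. Let $\Sel_a\subset H^1(G_{F^+,S\cup Q_j},M[t^a])$ be the dual Selmer group, with no condition at $S$. The invariants of a complex conjugation on $\ad\,x$ have rank $n(n-1)/2$. So the Greenberg--Wiles formula gives
\begin{equation}\label{GW}
\dim_k\Omega/t^a=ea+\dim_k\Sel_a-\dim_kH^0(G_{F^+},M[t^a]).
\end{equation}

As $\alpha_i$ is simple, the local condition contains $t^{C_1}$ times the unramified classes, for a constant $C_1$. So for $c\in\Sel_a$ the class $c'=t^{C_1}c$ is unramified at $Q_j$. Pairing with the direction $d\delta_i$ gives $w_i^*c'(\phi_i)w_i=0$. There are finitely many possible $c'$, so for large $j$ we get $w_i^*c'(\gamma_i)w_i=0$. By Lemma \ref{detect}, $t^C$ kills $\Sel_a$, where $C=C_1+2C_0$.

For $a=C$ and $a=C+1$, the group $\Sel_a$ is the full preimage of $\Sel_{2C+1}$, and the kernel of $\Sel_a\to\Sel_{2C+1}$ is $H^0(G_{F^+},M)$. The two images agree. Indeed, if $c\in\Sel_{C+1}$, then $t^Cc=\partial(t^Cm)$ for some $m\in M[t^{2C+1}]$, and $c-\partial m$ has values in $M[t^C]$. So (\ref{GW}) increases by exactly $e$ from $a=C$ to $a=C+1$.
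\end{proof}

\begin{lemma}\label{hensel}
Let $a>2C$. Let $A$ be a complete Noetherian local $\cL[[t]]$-algebra with $p\in t^aA$, whose structure map is congruent to that of $x$ modulo $t^a$. Let $I$ be an ideal with $A/I$ free of $t$-torsion. Then a solution of $f=0$ in $A/I$ congruent to $x$ modulo $t^a$ lifts to a solution in $A$ congruent to $x$ modulo $t^{a-C}$.
\end{lemma}

\begin{proof}
Lift the solution to $X^0\equiv x\bmod t^a$. Then $f(X^0)\in I\cap t^aA=t^aI$, and the Jacobian at $X^0$ times some matrix $J''$ is $t^C$. We have $f(X^0+t^CJ''Y)=f(X^0)+t^{2C}(Y+\mbox{higher terms})$, which vanishes for some $Y$ with entries in $t^{a-2C}I$.
\end{proof}

Fix a constant $m\ge3C+2$ such that points of $\cR$ over a discrete valuation ring that are congruent to $x$ modulo $t^{m-C}$, with $t\neq0$, are good. A simple eigenvalue and its eigenvectors deform with a constant loss of precision. So we can apply Proposition \ref{approx} with a constant precision, at least $m+1$, such that $y$ extends to an $\cO$-point of $\cR_\infty$, with $g_v=1$ and $\delta_i=0$, congruent to $x$ modulo $t^{m+1}$.

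We now enlarge $\cO$, and $k$ with it, as needed, and extend all rings to $\cO$. For each $v\in S_2$ choose $n$ distinct characters of $k(v)^\times$ of $p$-power order, and call the collection $\chi$. For $*\in\{1,\chi\}$ define quotients $R_v^*$ of the lifting rings of the trivial representation.

- For $v\in S_2$, inertia has the characteristic polynomials prescribed by $*$. The two rings agree modulo $\varpi$. Their components have dimension $n^2+1$ and characteristic $0$, and $R_v^\chi$ is geometrically irreducible (\cite[\S3]{Ta}, \cite[\S3]{Th1}).

- For $v_0$ we impose no condition. The ring is flat of dimension $n^2+1$.

- For $v|p$ we take the reduced ring of lifts whose finite quotients are subquotients of crystalline lattices, with weights in a fixed interval containing those of $y$. By \cite{Liu} its points in characteristic $0$ are crystalline, so its generic fibre is regular \cite{Ki}. By \cite{CL} and Lemma \ref{algebraize}, its $k'[[t]]$-points lie in $\cX_{n,\rm red}$. So its special fibre has dimension at most $n^2+[F_v:\Q_p]n(n-1)/2$.

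Put
$$R^*_\loc=\widehat\otimes_{v\in S}R_v^*,\qquad\cB^*=R^*_\loc[[t,X]]/(f),\qquad D=2+2q+n^2+n^2|S|.$$
Where the Jacobian has full rank, $\cB^*$ is flat with geometrically regular fibres over $R_\loc^*$. The components through such a point have dimension at most $\dim R^*_\loc+1+e\le D$. Those of dimension $D$ dominate components of $R^*_\loc$ of characteristic $0$, which for large $\cO$ are products of components of the $R_v^*$ \cite[Lemma 3.3]{BLGHT}.

\subsection{The automorphic side}

We regard $\Spec\cR$ and $\Spec\cB^*$ as closed subsets of $\Spec\cL[[t,X]]$. The dimension of a point is that of its closure.

\begin{prop}\label{support}
There are subsets $\cZ^1,\cZ^\chi\subset\Spec\cR$, stable under specialization, such that:

(a) they have the same points of characteristic $p$;

(b) $y\in\cZ^1$ and $x\notin\cZ^1$;

(c) every good point of $\cZ^*$ has a generization in $\Spec\cB^*$ of dimension at least $D$, which lies in $\cZ^*$ if its dimension is $D$.
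\end{prop}

\begin{proof}
{\it Step 1: modular forms.}
Consider $\cO$-valued algebraic modular forms, of the weight of $\pi$, on the definite unitary group for $F/F^+$ that is quasi-split at all finite places. The level is torsion-free at $v_0$, and Iwahori with character $*$ at $S_2$. At $Q_j$ it consists of the matrices whose last row reduces to $(0,\dots,0,a)$, with $a$ of order prime to $p$. Elsewhere it is hyperspecial. Let $\cS_j^*$ be the localization at the maximal ideal defined by $\bar x$ and by the values $\bar\alpha_i$ of the operators $U_{v_{i,j}}$. We use the following standard facts, with suitable normalizations (\cite[\S\S3.1--3.3]{CHT}, \cite[\S6]{Th1}, \cite{BC}).

- The module $\cS_j^*$ is finite free over $\cO[\Delta_j]$, where $\Delta_j$ is the $p$-part of $\prod_i k(v_{i,j})^\times$. Also $\cS_j^1/\varpi=\cS_j^\chi/\varpi$ as Hecke modules. A nilpotent Hecke operator has $\nu$-th power zero, where $\nu=(n!)^q$, since the local spaces of invariants at $Q_j$ have dimension at most $n!$.

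- Each eigensystem has a semisimple representation $r$ of $G_F$, factoring through its image in $\Gamma_j$. If $r$ is irreducible, it is cuspidal, is polarized with multiplier $\eps^{1-n}$, and satisfies the conditions defining the $R_v^*$.

- In that case $r$ has conductor at most $1$ at $v=v_{i,j}$. If $r$ is unramified, $\Delta_j$ acts trivially at $v$, and the eigenvalues of $U_v$ are those of Frobenius. If $r$ is the sum of a ramified character and an unramified representation, $U_v$ and $\Delta_j$ act through that character. Otherwise $r$ has a Steinberg block of size $2$, and $U_v$ acts by one of its two Frobenius eigenvalues.

Let $\mathbb A$ be the affine space with the following coordinates: the $\zeta_i$, the $\alpha_i$, the multipliers of the generators of $\Phi$, and finitely many coefficients of characteristic polynomials generating the ring of $n$-dimensional determinants of $\Phi^0$ \cite{Ch}. Its completion at $\bar x$ is
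$$P=\cO[[\zeta_1-1,\dots,\zeta_q-1,u_1,\dots,u_s]].$$
This ring maps to $\cR$. It acts on $\cS_j^*$ through $\Phi\to\Gamma_j$ and Chebotarev's theorem, with $\alpha_i$ acting by $U_{v_{i,j}}$ and $\zeta_i$ by the generator of the $i$-th factor of $\Delta_j$ corresponding to $\tau_i$. We may assume that the annihilators of the $\cS_j^*$ converge to an ideal $I^*$.

Let $h_i(Y)$ be the quotient of the characteristic polynomial of $\phi_i$ on division by $Y-\alpha_i$. Put
$$\fd_j=\prod_ih_i(\alpha_i)\,h_i(\mathbf Nv_{i,j}\,\alpha_i)\,h_i(\alpha_i/\mathbf Nv_{i,j})\in P.$$
It tends to $\fd=\prod h_i(\alpha_i)^3$, which is nonzero at good points. Call an eigensystem {\it plain} if $r$ is irreducible and $\fd_j\ne0$. This excludes Steinberg blocks at $Q_j$, so a plain eigensystem satisfies
\begin{equation}\label{inertia}
h_i(\alpha_i)(r(\tau_i)-1)=(\zeta_i-1)h_i(r(\phi_i)).
\end{equation}
At any good point, some discriminant $\mathfrak f=\det(\tr(g_ag_b))$ of $n^2$ elements of $\Phi^0$ is nonzero, while $\mathfrak f$ vanishes when $r$ is reducible. Hence:
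\begin{equation}\label{kill}
\mbox{if $\beta\in P$ vanishes on the plain eigensystems of $\cS_j^*$, then $(\mathfrak f\fd_j\beta)^\nu\cS_j^*=0$.}
\end{equation}

{\it Step 2: the support.}
The Koszul complex on the $u_i$ resolves $\cS_j^*$ by finite free modules over $\cO[\Delta_j][[u]]$. Let $K_j$ be its dual, in degrees $0,\dots,s$. Fix a nonprincipal ultrafilter $\mathcal U$, and put $K=\varprojlim_a\prod_{\mathcal U}K_j/\fm_P^a$. At each level $a$ the terms are flat over $P/\fm_P^a$, hence free. So the terms of $K$ are completions of free $P$-modules, possibly of infinite rank, and are flat. For a finite $P$-module $A$,
$$H^0(K\otimes A)=\varprojlim_a\prod_{\mathcal U}\Hom_P(\cS_j^*,A/\fm_P^aA).$$
Let $\cZ^*_P$ be the set of primes $\fp$ with $H^0(K\otimes P/\fp)\ne0$. This module is torsion-free over $P/\fp$, so the condition is equivalent to $H^0(K\otimes\kappa(\fp))\neq0$. Let $\cZ^*$ be the preimage of $\cZ_P^*$. Then (a) is clear.

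Let $\fp\in\cZ_P^*$ and $\fp\subset\fp'$. The coordinates of a nonzero class generate a nonzero ideal $J\subset P/\fp$, and the class lies in $H^0(K\otimes J)$. There is a nonzero map $J\to P/\fp'$, and it sends the class to a nonzero one. So $\cZ^*$ is stable under specialization.

The oldforms of $\pi$ give surjections $\cS_j^1\to\cO$, on whose targets $P$ acts by characters tending to $y$. So $y\in\cZ^1$.

A plain eigensystem with all $\zeta_i=1$ is unramified at $Q_j$. So its $r$ belongs to a finite list $r_1,r_2,\dots$ independent of $j$. Let $g\in\Phi^0$, with image $g_j\in\Gamma_0$. Then $(\mathfrak f\fd_j\prod_b(\tr g-\tr r_b(g_j)))^\nu$ kills the $\Delta_j$-coinvariants of $\cS_j^1$. If $x\in\cZ^1$, the limit of these elements vanishes at $x$, so $\tr x(g)$ is algebraic over $k$. Then all traces of $x$ lie in $k$. This is impossible, as $x$ is absolutely irreducible with infinite image. This proves (b).

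{\it Step 3: dimensions.}
Let $\fq\in\cZ^*$ be good, above $\fp\in\Spec P$. Choose $\eta\subset\fp$ minimal such that $K\otimes\kappa(\eta)$ is not acyclic, and let $h$ be its height. By minimality and flatness, the cohomology of $K_\eta$ is supported at the closed point. Let $i\le s$ be its lowest nonzero degree. Koszul duality over the regular ring $P_\eta$ gives
$$H^{i-h}(K\otimes\kappa(\eta))=\mathrm{Ext}^i(\kappa(\eta),K_\eta)=\Hom(\kappa(\eta),H^i(K_\eta))\ne0.$$
So $h\le s$, that is, $\dim P/\eta\ge q+1$. If equality holds, then $i=h$ and $\eta\in\cZ_P^*$. The annihilator of $\cS_j^*$ acts null-homotopically on $K_j$, and the homotopies pass to the limit. So $I^*\subset\eta$.

Let $Z\subset\mathbb A$ be the schematic image of the good locus of $X$. That locus is smooth over $Z$ of relative dimension $D-q-1$. Indeed, absolutely irreducible representations of $\Phi^0$ form a $\mathrm{PGL}_n$-torsor over their determinants \cite[2.22--2.23]{Ch}. Their extensions to $\Phi$ with given multiplier form a $\mathbb G_m$-torsor over a closed invariant subscheme. The framings, the pairs $(w_i,w_i^*)$ and $t$ contribute $n^2|S|+q+1$.

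Plain eigensystems are points of $Z$. Passing to the limit in (\ref{kill}) shows that $\eta$ lies on $Z$. By smoothness, the component of $X\times_Z\Spec P/\eta$ through the image of $\fq$ dominates $\Spec P/\eta$. By the dimension formula and excellence, its completion at $\bar x$ is equidimensional of dimension $\dim P/\eta+D-q-1$. So $\fq$ has a generization above $\eta$ of dimension at least $D$, which lies in $\cZ^*$ in case of equality.

{\it Step 4: the equations.}
It remains to show that the good points of $\Spec\cR/I^*\cR$ lie in $\Spec\cB^*$. It suffices to treat points $\xi$ with values in a discrete valuation ring $A$ with finite residue field, as these are dense.

Let $\mathcal A_j$ be the image of $P[\Phi^0]$ in $\prod M_n(\overline\Q_p)$, the product being over the plain eigensystems of $\cS^*_j$. If $\beta\in P[\Phi^0]$ maps to zero, then (\ref{kill}) applies to each $\tr(\beta g_a)$. So $\xi(\tr(\beta g_a))$ tends to $0$ with $j$, uniformly in $\beta$. As $\xi(\mathfrak f)\ne0$, so does the matrix $\xi(\beta)$.

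Thus, for any $a$ and all large $j$, the action of $P[\Phi^0]$ on $(A/\fm_A^a)^n$ factors through $\mathcal A_j$. Now $\mathcal A_j$ is a lattice in a representation of the image of $G_F$ in $\Gamma_j$, crystalline above $p$ with the given weights. So $\xi$ modulo $\fm_A^a$ comes from $\Gamma_j$, and satisfies the conditions at $p$. The multiplier and the conditions at $S_2$ are identities in $P$, and pass to $\xi$ in the same way. So does (\ref{inertia}), which at a good point says that $r(\tau_i)=1+\delta_iw_iw_i^*$. Hence $\xi$ is a point of $\cR_\infty\otimes_\cL R_\loc^*$, a quotient of $\cB^*$.
\end{proof}

\subsection{Joining $y$ to $x$}

We show that $x\in\cZ^1$. This contradicts Proposition \ref{support}(b), and so proves Theorem \ref{finite}.

The local components of $\pi$ are generic, so $R^1_\loc$ is regular at $y$ (\cite[Lemma 1.3.2]{BLGGT}, \cite{Ki}). Hence so is $\cB^1$. By Proposition \ref{support}, the unique component $\mathcal C$ of $\Spec\cB^1$ through $y$ lies in $\cZ^1$. It dominates a component $C_1\times C_2$ of $R^1_\loc$, where $C_1$ refers to the places $S_1=S_p\cup\{v_0\}$ and $C_2$ to $S_2$. The restriction $x_{S_1}$ of $x$ lies on $C_1$. Above $p$ this is Proposition \ref{approx}(iii), and at $v_0$ both $x$ and $y$ are unramified.

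Consider the rings
$$A_1=\cO[[t,s]]/(st^m-t_0^{m+1}),\qquad A_2=k[[t',t,s]]/(st^m-t'^{\,m+1}).$$
They are domains, because for suitable weights their graded rings have the form $k[a,t,s]/(st^m-a^i)$.

Make $A_1$ an $R^1_\loc$-algebra by the restrictions of $y$, which are trivial modulo $t^mA_1$. By Lemma \ref{hensel} there is an $A_1$-point of $\cB^1$ that gives $y$ at $t=s=t_0$. It lies in $\mathcal C$. At $\varpi=s=0$ it gives a $k[[t]]$-point $z\in\mathcal C$. This point is congruent to $x$ modulo $t^{m-C}$, so it is good. It lies above the {\it closed} point of $R^1_\loc$, so it is also a point of $\cB^\chi$.

The local ring $\cB^*_z$ is faithfully flat over $R^*_\loc$. The preimage in its spectrum of any component $\Spec R'$ of $R^*_\loc$ is irreducible. To see this, let $\tilde R'$ be the normalization of $R'$, a local ring with finite residue field $k'$. Then $\cB^*_z\otimes\tilde R'$ is normal, since the fibres are geometrically regular. It is local, since $k'\otimes_kk((t))$ is a field. So it is a domain.

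It follows that $\mathcal C$ contains a generization $\fq$ of $z$ above the point of $C_1\times C_2$ given by $x_{S_1}$ and the trivial representations at $S_2$. This point has characteristic $p$, so $\fq\in\cZ^\chi$. By Proposition \ref{support}(c), $\fq$ lies on a component $\mathcal C'\subset\cZ^\chi$ of $\Spec\cB^\chi$ of dimension $D$. As the $R_v^\chi$ are irreducible for $v\in S_2$, $\mathcal C'$ dominates a component $C'=C_1'\times\prod_{v\in S_2}\Spec R_v^\chi$, with $x_{S_1}\in C_1'$. Since $x$ is unramified at $S_2$, its restriction to all of $S$ lies on $C'$. By the previous paragraph, $\mathcal C'$ contains every irreducible subset of $\Spec\cB^\chi$ that lies above $C'$ and passes through $z$.

Finally, make $A_2$ an $R^\chi_\loc$-algebra by the restrictions of $x$, with $t'$ in place of $t$. Let $I=(t'-t,s-t)\cap(t',s)$, so that $A_2/I=k[[t]]\times_kk[[t]]$. The pair $(x,z)$ is a solution of $f=0$ in $A_2/I$, congruent to $x$ modulo $t^{m-C-1}$. As $m-C-1>2C$, Lemma \ref{hensel} lifts it to $A_2$. The image of $\Spec A_2$ is irreducible, lies above $C'$, and contains $z$ and $x$. So $x\in\mathcal C'\subset\cZ^\chi$, and $x\in\cZ^1$ by Proposition \ref{support}(a). $\Box$

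\end{document}
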